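\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\BF{\mathbb F}
\def\BP{\mathbb P}
\def\ot{\otimes}
\def\rk{\mathbf R}
\def\ur{\underline{\mathbf R}}
\def\ck{\mathbf{CR}}
\def\uck{\underline{\mathbf{CR}}}
\def\cG{\mathcal G}
\def\cA{\mathcal A}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[The cactus rank of matrix multiplication]{The cactus rank of $n\times n$ matrix multiplication is at least $\frac{11}{4}n^2-3n+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every characteristic the cactus rank of $n\times n$ matrix multiplication is at least $\frac{11}{4}n^2-3n+1$. No linear flattening can certify $2n^2$. The bound also holds for rank, where it improves the known bounds for moderate $n$, starting at $n=5$. In the other direction we show, for even $n$, that the cactus rank is at most $\frac72n^2+2$ and the border cactus rank is at most $3n^2+4n+2$. This lowers the cactus barrier for matrix multiplication from about $6n^2$ to about $3n^2$.
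\end{abstract}
\maketitle

\section{Results and context}

Let $\BF$ be an algebraically closed field and let $A,B,C$ be finite dimensional vector spaces over it. We regard a tensor $T\in A^*\ot B^*\ot C^*$ as a trilinear form on $A\times B\times C$. Its {\it rank} $\rk(T)$ is the least number of points of the Segre variety $\BP A^*\times \BP B^*\times \BP C^*$ whose span contains $T$. Its {\it cactus rank} $\ck(T)$ is the least length of a finite subscheme of the Segre variety whose span contains $T$, so the points may be infinitely near one another. The {\it border rank} $\ur(T)$ is the least $r$ such that $T$ is in the Zariski closure of the tensors of rank at most $r$. The {\it border cactus rank} $\uck(T)$ is obtained from cactus rank in the same way. Thus
$$
\uck(T)\le \ck(T)\le \rk(T)\qquad\text{and}\qquad \uck(T)\le\ur(T)\le \rk(T).
$$

The tensor studied here is matrix multiplication,
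$$
M_n(a,b,c)=\tr(abc),\qquad a,b,c\in \Mat_n(\BF).
$$
Over the complex numbers, Landsberg and Ottaviani \cite{LO} proved $\ur(M_n)\ge 2n^2-n$ using Koszul flattenings. Landsberg and Micha\l ek \cite{LM} raised this to $2n^2-\lceil\log_2 n\rceil-1$. In \cite{Lnontriv}, Landsberg showed that Koszul flattenings give nontrivial equations for tensors in $\mathbb C^m\ot\mathbb C^m\ot\mathbb C^m$ up to border rank about $2m$, and pointed out that $M_n$ satisfies the last of these equations. Lovitz \cite{Lov} recently showed that no linear flattening gives a lower bound larger than $2m-1$. He also constructed explicit tensors of border rank at least $3m-o(m)$. For matrix multiplication the constant $2$ has not been passed.

Cactus rank enters this story as an obstacle. Linear flattenings bound $\uck$ and not only $\ur$, see \cite{Gal,Bu}, and border apolarity also has a version for $\uck$, see \cite{BB26}. Since $\uck(T)\le 6m-4$ for every $m\times m\times m$ tensor \cite{Gal2,Bu}, an argument that applies to all finite schemes cannot prove more than that. This is the {\it cactus barrier}. (Equations that distinguish border rank from border cactus rank were found in \cite{DM}.) To know what the barrier means for matrix multiplication one needs to know $\ck(M_n)$ and $\uck(M_n)$. As far as we are aware, the known estimates for both were the flattening bound $2n^2-n$ and the general upper bound of about $6n^2$.

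\begin{theorem}\label{main}
For all $n$, and in every characteristic,
$$
\ck(M_n)\ \ge\ \tfrac{11}{4}n^2-3n+1 .
$$
\end{theorem}

We know of no earlier lower bound for matrix multiplication that exceeds $2n^2$ and allows nonreduced schemes. The bounds beyond $2n^2$ for rank in \cite{Bl1,Lrank} use the substitution method, which removes the points of a decomposition one at a time.

Rank does not increase when the field is enlarged, so Theorem \ref{main} gives:

\begin{corollary}\label{rankcor}
Over every field, $\rk(M_n)\ge \frac{11}{4}n^2-3n+1$.
\end{corollary}

This improves Bl\"aser's bound $\frac52n^2-3n$ of \cite{Bl1} for every $n$, and his bound $2n^2+n-2$ of \cite{Bl2} for $n\ge5$. For $n=5,6,7$ it gives $55,82,115$ in place of $53,76,103$. Over $\mathbb C$, Landsberg \cite{Lrank} proved
$$
\rk(M_n)\ge \Big(3-\frac1{p+1}\Big)n^2-\Big(1+2p\binom{2p}{p-1}\Big)n\qquad (p\le n-1),
$$
which is stronger than Corollary \ref{rankcor} for large $n$ and weaker for all $n\le 8000$. The improved linear terms of \cite{MR} shorten this range.

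Theorem \ref{main} also restricts approximate algorithms. Suppose $M_n$ is the limit of a curve of tensors, each in the span of $r$ distinct points of the Segre variety. The points converge to a scheme of length $r$. The span of this scheme may be smaller than the limit of the spans, which is the source of the {\it wild} examples of \cite{BB15}.

\begin{corollary}
In any such approximation with $r<\frac{11}{4}n^2-3n+1$, the span of the limiting scheme does not contain $M_n$.
\end{corollary}

We had hoped to prove $\ur(M_n)\ge(2+\epsilon)n^2$ for some $\epsilon>0$. We did not succeed, and this paper gives no new lower bound for border rank. The next two results limit the arguments that could give one.

\begin{theorem}\label{upper}
Let $n$ be even. Then
\begin{enumerate}
\item $\ck(M_n)\le \frac72n^2+2$,
\item $\uck(M_n)\le 3n^2+4n+2$.
\end{enumerate}
For odd $n$ the same bounds hold with $n+1$ in place of $n$ on the right.
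\end{theorem}

So $\ck(M_n)/n^2$ lies asymptotically between $2.75$ and $3.5$, and no method subject to the cactus barrier can prove more than $3n^2+O(n)$ for the border rank of $M_n$.

The proof of Theorem \ref{main} uses a commutative algebra together with a nondegenerate bilinear form on it. Once limits are allowed, commutativity alone gives almost nothing beyond $2n^2$:

\begin{proposition}\label{algprop}
There is a commutative algebra $\cA_n$ of dimension $2n^2+n+1$ such that $M_n$ is a limit of restrictions of the multiplication tensor of $\cA_n$.
\end{proposition}

We now describe the proof of Theorem \ref{main}. A scheme of length $r$ spanning $M_n$ places $A$, $B$ and $C$ inside one algebra $R$ of dimension at most $r$. We choose a rank one matrix in each factor to be the unit of $R$. The corresponding slices of $M_n$ have rank only $n$, so the three subspaces become almost orthogonal to one another. This forces $r$ to be at least about $3n^2$ minus the dimension of their common intersection. The intersection consists of commuting triples of matrices, and its dimension is at most $\frac14n^2+1$.

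Several ingredients come from earlier work. The alternating form in \S\ref{lowersect} is modeled on the skew-symmetric block matrix of Strassen's equations \cite{Str}, here with one slice from each factor rather than three from the same factor. Lemma \ref{schur} is a variant of Schur's bound on spaces of commuting matrices \cite{Schur}, and its proof uses an argument of Flanders \cite{Fl}. Lemma \ref{cubic} is the construction of Bernardi and Ranestad \cite{BR}, which also underlies the bound $6m-4$. Cubic forms that restrict to $M_n$ were studied in \cite{CHILO}.

\section{Proof of Theorem \ref{main}}\label{lowersect}

We first restate the definition of cactus rank in terms of algebras. This description is standard.

\begin{lemma}\label{algebra}
Let $T\ne0$. Then $\ck(T)\le r$ if and only if there are a commutative unital algebra $R$ of dimension at most $r$, linear maps $\alpha:A\to R$, $\beta:B\to R$, $\gamma:C\to R$, and a linear form $\phi$ on $R$, such that
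\begin{equation}\label{dec}
T(a,b,c)=\phi\big(\alpha(a)\beta(b)\gamma(c)\big)\qquad\text{for all }a,b,c,
\end{equation}
and none of $\alpha(A)$, $\beta(B)$, $\gamma(C)$ is contained in a maximal ideal of $R$.
\end{lemma}

\begin{proof}
A finite subscheme $Z$ of the Segre variety has $T$ in its span exactly when $T$, viewed as a linear form on $A\ot B\ot C=H^0(\mathcal O(1,1,1))$, factors through restriction to $Z$. Given such a $Z$, let $R$ be its coordinate ring and trivialize $\mathcal O(1,0,0)$, $\mathcal O(0,1,0)$ and $\mathcal O(0,0,1)$ on $Z$. Restriction of sections gives $\alpha,\beta,\gamma$. The condition on maximal ideals holds because these line bundles have no base points.

Conversely, $\alpha,\beta,\gamma$ define a morphism from $\operatorname{Spec}R$ to the Segre variety. Its scheme-theoretic image has length at most $\dim R$, and by \eqref{dec} it has $T$ in its span.
\end{proof}

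Take $T=M_n$ and $r=\ck(M_n)$, and fix $R,\alpha,\beta,\gamma,\phi$ as in the lemma. Define
$$
\langle f,g\rangle=\phi(fg),\qquad f,g\in R.
$$
The radical of this symmetric form is a proper ideal on which $\phi$ vanishes. Passing to the quotient preserves the conditions of the lemma, so we may assume that the form is nondegenerate. The maps $\alpha,\beta,\gamma$ are injective. For example, if $\alpha(a)=0$ then $\tr(abc)=0$ for all $b,c$, and so $a=0$.

Each of the finitely many maximal ideals $\mathfrak m$ of $R$ gives a nonzero linear form $a\mapsto\alpha(a)\bmod\mathfrak m$ on $A$. The rank one matrices form an irreducible variety that spans $A$, so $\alpha(a_0)$ is invertible for a general rank one matrix $a_0$. The same holds in $B$ and $C$. Choose rank one matrices $a_0,b_0,c_0$ such that $\alpha(a_0),\beta(b_0),\gamma(c_0)$ are invertible and $\tr(a_0b_0c_0)\neq0$.

The tensor $M_n$ is invariant under $(a,b,c)\mapsto(PaQ^{-1},QbS^{-1},ScP^{-1})$ for invertible $P,Q,S$. Since $\tr(a_0b_0c_0)\ne0$, such a change of bases and a rescaling make $a_0,b_0,c_0$ all equal to the matrix $E$ with a one in position $(1,1)$ and zeros elsewhere. Divide $\alpha,\beta,\gamma$ by $\alpha(E),\beta(E),\gamma(E)$ respectively, and absorb the product of these three units into $\phi$. The form stays nondegenerate, and now
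$$
\alpha(E)=\beta(E)=\gamma(E)=1.
$$
Substituting $E$ for one argument in \eqref{dec} gives
\begin{equation}\label{pairings}
\langle\alpha(a),\beta(b)\rangle=(ab)_{11},\quad
\langle\beta(b),\gamma(c)\rangle=(bc)_{11},\quad
\langle\gamma(c),\alpha(a)\rangle=(ca)_{11}.
\end{equation}

We know nothing about the pairings of $\alpha(A)$, $\beta(B)$ or $\gamma(C)$ with themselves. The following construction makes them cancel. Give $R\oplus R$ the nondegenerate alternating form
$$
\omega\big((f,g),(f',g')\big)=\langle f,g'\rangle-\langle g,f'\rangle,
$$
and define $\Phi:A\oplus B\oplus C\to R\oplus R$ by
$$
\Phi(a,b,c)=\big(\alpha(a)-\gamma(c),\ \beta(b)-\gamma(c)\big).
$$
When $\omega(\Phi(a,b,c),\Phi(a',b',c'))$ is expanded, the two terms $\langle\gamma(c),\gamma(c')\rangle$ cancel. By \eqref{pairings} what remains is
\begin{equation}\label{pullback}
(ab'-a'b)_{11}+(bc'-b'c)_{11}+(ca'-c'a)_{11}.
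\end{equation}
This depends only on the first row and first column of each matrix, that is, on $6n-3$ coordinates of $A\oplus B\oplus C$. An alternating form has even rank, so the restriction of $\omega$ to the image $L$ of $\Phi$ has rank at most $6n-4$. Therefore
$$
\dim L-(6n-4)\ \le\ \dim(L\cap L^\perp)\ \le\ \dim L^\perp\ \le\ 2r-\dim L .
$$
The kernel of $\Phi$ is
$$
\cG=\{(a,b,c)\mid \alpha(a)=\beta(b)=\gamma(c)\},
$$
and $\dim L=3n^2-\dim\cG$. We have shown that
\begin{equation}\label{mainineq}
r\ \ge\ 3n^2-3n+2-\dim\cG .
\end{equation}

It remains to bound $\dim\cG$. Let $(a,b,c)$ and $(a',b',c')$ be in $\cG$. Since $R$ is commutative,
$$
\alpha(a)\beta(b')=\beta(b)\alpha(a')=\alpha(a')\beta(b).
$$
By \eqref{dec}, $\tr(ab'c'')=\tr(a'bc'')$ for every matrix $c''$, so $ab'=a'b$. The other two pairs of factors are treated in the same way, and we obtain
\begin{equation}\label{commute}
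ab'=a'b,\qquad bc'=b'c,\qquad ca'=c'a .
\end{equation}
Moreover, each of the three projections of $\cG$ is injective, because $\alpha,\beta,\gamma$ are injective.

\begin{lemma}\label{schur}
Let $U,V,W$ be vector spaces of dimension $k$, and let
$$
\mathcal H\subset \Hom(V,U)\oplus\Hom(W,V)\oplus\Hom(U,W)
$$
be a linear subspace whose three projections are injective. If \eqref{commute} holds for any two elements of $\mathcal H$, then $\dim\mathcal H\le\frac14(k+1)^2$.
\end{lemma}

\begin{proof}
Assume $\mathcal H\neq0$, and write its elements as $h=(a_h,b_h,c_h)$. For $w\in W$ consider the evaluation map
$$
e_w:\mathcal H\to V,\qquad h\mapsto b_hw,
$$
and let $v_1$ be the largest rank of $e_w$ as $w$ varies. Likewise let $w_1$ be the largest rank of $h\mapsto c_hu$ for $u\in U$, and let $u_1$ be the largest rank of $h\mapsto a_hv$ for $v\in V$. These three numbers lie between $1$ and $k$. We claim that
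\begin{equation}\label{claim}
\dim\mathcal H\ \le\ w_1+v_1(k-w_1).
\end{equation}

Choose $u\in U$ such that $W_1=\{c_hu\mid h\in\mathcal H\}$ has dimension $w_1$. The subspace $\mathcal H_1=\{h\mid c_hu=0\}$ has codimension $w_1$. For $h\in\mathcal H_1$ and any $h'\in\mathcal H$ we have $b_hc_{h'}u=b_{h'}c_hu=0$. So $b_h$ vanishes on $W_1$ for all $h\in\mathcal H_1$. If $W_1=W$, then $\mathcal H_1=0$ and \eqref{claim} holds.

Otherwise, choose $w\notin W_1$ such that the image $V_1$ of $e_w$ has dimension $v_1$. This is possible because both conditions are open and nonempty. Put $\mathcal H_2=\mathcal H_1\cap\ker e_w$, which has codimension at most $v_1$ in $\mathcal H_1$.

For $h\in\mathcal H_2$ the image of $b_h$ lies in $V_1$. Indeed, suppose $b_hw'\notin V_1$ for some $w'\in W$, and choose $h_1,\dots,h_{v_1}$ that $e_w$ maps to a basis of $V_1$. The vectors
$$
b_{h_1}(w+tw'),\ \dots,\ b_{h_{v_1}}(w+tw'),\ b_hw'
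$$
are linearly independent for $t=0$, hence for general $t$. For $t\ne0$ they all lie in the image of $e_{w+tw'}$, since $b_hw=0$. This contradicts the maximality of $v_1$.

Thus $h\mapsto b_h$ embeds $\mathcal H_2$ in $\Hom\big(W/(W_1+\BF w),V_1\big)$, and
$$
\dim\mathcal H\le w_1+v_1+v_1(k-w_1-1).
$$
This is \eqref{claim}.

The hypotheses are invariant under cyclic permutation of the three factors. So \eqref{claim} and its two analogues show that $\dim\mathcal H-k$ is at most each of the nonnegative numbers
$$
(v_1-1)(k-w_1),\qquad (w_1-1)(k-u_1),\qquad (u_1-1)(k-v_1).
$$
Their product is also the product of $(x-1)(k-x)$ over $x=u_1,v_1,w_1$, and each of these factors is at most $\frac14(k-1)^2$. Hence $\dim\mathcal H\le k+\frac14(k-1)^2=\frac14(k+1)^2$.
\end{proof}

The space $\cG$ contains $(E,E,E)$. For $(a,b,c)\in\cG$, the identities \eqref{commute} therefore give $aE=Eb$, $bE=Ec$ and $cE=Ea$. The first says that the first column of $a$ and the first row of $b$ vanish outside position $(1,1)$, and that $a_{11}=b_{11}$. Together the three say that, in matrices,
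$$
a=\begin{pmatrix}\lambda&0\\0&\tilde a\end{pmatrix},\qquad
b=\begin{pmatrix}\lambda&0\\0&\tilde b\end{pmatrix},\qquad
c=\begin{pmatrix}\lambda&0\\0&\tilde c\end{pmatrix}
$$
with the same scalar $\lambda$. The elements of $\cG$ with $\lambda=0$ form a hyperplane, to which Lemma \ref{schur} applies with $k=n-1$. Hence $\dim\cG\le\frac14n^2+1$. Substituting in \eqref{mainineq} gives
$$
r\ \ge\ 3n^2-3n+2-\tfrac14n^2-1\ =\ \tfrac{11}{4}n^2-3n+1,
$$
which proves the theorem.\qed

\begin{remark}
The argument does not pass to limits. It uses three slices of $M_n$ of rank $n$, and a general tensor near $M_n$ has no slices of small rank. One can try to work instead with slices that are close to having small rank. But the error terms are then multiplied by products in $R$ that need not stay bounded along the approximation, and we were unable to control them.
\end{remark}

\section{Proof of Theorem \ref{upper}}

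Both parts come from writing a tensor as a restriction of a symmetric trilinear form in few variables.

\begin{lemma}\label{cubic}
Let $f$ be a symmetric trilinear form on a vector space $N$. Suppose $T(a,b,c)=f(\alpha(a),\beta(b),\gamma(c))$ for some linear maps $\alpha,\beta,\gamma$ from $A,B,C$ to $N$. Then $\ck(T)\le2\dim N+2$.
\end{lemma}

\begin{proof}
Let $R=\BF\oplus N\oplus N^*\oplus\BF$, graded in degrees $0,1,2,3$. The product of $x,y\in N$ is $f(x,y,\cdot)\in N^*$, the product of $x\in N$ and $\xi\in N^*$ is $\xi(x)$ in degree $3$, and products of degree above $3$ vanish. Since $f$ is symmetric, $R$ is commutative and associative. Let $\phi$ be the projection to degree $3$.

Choose nonzero linear forms $\lambda,\mu,\nu$ on $A,B,C$, and replace $\alpha,\beta,\gamma$ by $\lambda\cdot1+\alpha$, $\mu\cdot1+\beta$, $\nu\cdot1+\gamma$. Their images are not contained in the unique maximal ideal of $R$. The degree $3$ part of the triple product is unchanged, so Lemma \ref{algebra} applies.
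\end{proof}

We specify $f$ by a sum of products $\ell_1\ell_2\ell_3$ of linear forms on $N$. Such a product contributes
\begin{equation}\label{polar}
\sum_{\sigma\in\mathfrak S_3}\ell_{\sigma(1)}(x)\,\ell_{\sigma(2)}(y)\,\ell_{\sigma(3)}(z)
\end{equation}
to $f(x,y,z)$. No division is involved, so this works in every characteristic.

Write $n=2k$. The statement for odd $n$ will follow from the even case, because $M_n$ is a restriction of $M_{n+1}$ and the hypothesis of Lemma \ref{cubic} is preserved by restriction.

\begin{proof}[Proof of (1)]
Let $N$ be the space of $7$-tuples $(g,p,q,s,x,y,z)$ of $k\times k$ matrices. Define $\alpha,\beta,\gamma$ by reading off blocks as follows, with the three coordinates not shown set to zero in each case:
$$
a=\begin{pmatrix}s&g\\x&p\end{pmatrix},\qquad
b=\begin{pmatrix}p&g\\y&q\end{pmatrix},\qquad
c=\begin{pmatrix}q&g\\z&s\end{pmatrix}.
$$
Let $f$ be the form specified by
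$$
\tr(pqs)+\tr(sgz)+\tr(gyq)+\tr(gqz)+\tr(xpg)+\tr(xgs)+\tr(pyg).
$$
To evaluate $f(\alpha(a),\beta(b),\gamma(c))$ we assign the three letters of each term to $a,b,c$ in all possible ways, and keep the assignments in which each letter occurs in its matrix. The first term has two such assignments. They give
$$
\tr(a_{22}b_{22}c_{22})+\tr(a_{11}b_{11}c_{11}),
$$
where subscripts now denote blocks. Each of the other six terms has exactly one. In order, they give
\begin{gather*}
\tr(a_{11}b_{12}c_{21}),\qquad \tr(a_{12}b_{21}c_{11}),\qquad \tr(a_{12}b_{22}c_{21}),\\
\tr(a_{21}b_{11}c_{12}),\qquad \tr(a_{21}b_{12}c_{22}),\qquad \tr(a_{22}b_{21}c_{12}).
\end{gather*}
These are the eight terms of $\tr(abc)$. Since $\dim N=7k^2$, Lemma \ref{cubic} gives $\ck(M_n)\le14k^2+2=\frac72n^2+2$.
\end{proof}

\begin{remark}
The triples in which only the common block $g$ is nonzero satisfy \eqref{commute} and form a space of dimension $\frac14n^2$. So the leading term in Lemma \ref{schur} cannot be improved.
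\end{remark}

\begin{proof}[Proof of (2)]
We now work with the $3n^2$ individual entries $a_{ij},b_{jl},c_{li}$, where $1\le i,j,l\le n$. Call $b_{jl}$ even or odd according to the parity of $j+l$. Each row and each column of $b$ has $k$ entries of each parity. Form pairs of entries of three types, using any bijections:
\begin{itemize}
\item[(i)] For $2\le j\le n$, pair the $k$ entries $a_{ij}$ with $i\le k$ with the $k$ even entries in row $j-1$ of $b$. Give these $a_{ij}$ weight $j$.
\item[(ii)] For $2\le l\le n$, pair the $k$ odd entries $b_{jl}$ in column $l$ of $b$ with the $k$ entries $c_{l-1,i}$ with $i\le k$. Give these $b_{jl}$ weight $l$.
\item[(iii)] For $k+2\le i\le n$, pair the $n$ entries $c_{li}$ in column $i$ of $c$ with the $n$ entries in row $i-1$ of $a$. Give these $c_{li}$ weight $i$.
\end{itemize}
All other entries have weight zero. The pairs are disjoint, and there are $2k(n-1)+(k-1)n=\frac32n^2-2n$ of them.

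Let $N$ have one basis vector for each pair and one for each unpaired entry, so that
$$
\dim N=\tfrac32n^2+2n.
$$
For an entry $e$, let $v_e$ be the basis vector to which it belongs and $\ell_e$ the corresponding coordinate. For $t\ne0$, let $\alpha_t,\beta_t,\gamma_t$ send the matrix unit at the entry $e$ to $t^{\wt(e)}v_e$. Let $f_t$ be the form specified by
$$
\sum_{i,j,l}t^{-\wt(a_{ij})-\wt(b_{jl})-\wt(c_{li})}\,\ell_{a_{ij}}\ell_{b_{jl}}\ell_{c_{li}},
$$
and put $T_t(a,b,c)=f_t(\alpha_t(a),\beta_t(b),\gamma_t(c))$. By Lemma \ref{cubic}, $\ck(T_t)\le3n^2+4n+2$ for all $t\neq0$.

Fix $i,j,l$ and consider the six terms of \eqref{polar}. The identity permutation contributes $a_{ij}b_{jl}c_{li}$.

The transposition of the first two factors contributes only if both $a_{ij}$ and $b_{jl}$ are in pairs of type (i). In that case $a_{ij}$, of weight $j$, is replaced by its partner, of weight zero. The entry $b_{jl}$, of weight zero, is replaced by its partner in column $j+1$ of $a$, of weight $j+1$. So the term carries the factor $t^{(j+1)-j}=t$. In the same way, the other two transpositions contribute only through pairs of type (ii) and type (iii) respectively, with the factors $t^{(l+1)-l}=t$ and $t^{(i+1)-i}=t$.

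The two cycles of length three contribute nothing. One would need $a_{ij}$ to be in a pair of type (i) and $c_{li}$ in a pair of type (iii), so that $i\le k$ and $i\ge k+2$. The other would need $a_{ij}$ to be in a pair of type (iii) and $c_{li}$ in a pair of type (ii), so that $i\ge k+1$ and $i\le k$.

Hence $T_t=M_n+tT'$ for a tensor $T'$ independent of $t$, and $\uck(M_n)\le 3n^2+4n+2$.
\end{proof}

\section{The algebras $\cA_n$}

Let $N$ have basis $x_{ij}$ with $1\le i\le n$ and $0\le j\le n$, and let $E_{il}$ denote the matrix units. Put
$$
\cA_n=\BF\oplus N\oplus\Mat_n(\BF),
$$
graded in degrees $0,1,2$. Define
$$
x_{ij}\cdot x_{l,j-1}=x_{l,j-1}\cdot x_{ij}=E_{il}\qquad(1\le i,j,l\le n),
$$
and let all other products of basis elements of positive degree be zero. Any product of three elements of positive degree vanishes, so $\cA_n$ is associative. It is commutative and has dimension $2n^2+n+1$.

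For $t\ne0$ define linear maps from $\Mat_n(\BF)$ to $N$ by
$$
\alpha_t(a)=\sum_{i,j=1}^nt^{-j}a_{ij}x_{ij},\qquad
\beta_t(b)=\sum_{j,l=1}^nt^{j}b_{jl}x_{l,j-1}.
$$
The product of the terms indexed by $a_{ij}$ and $b_{j'l}$ vanishes unless $j'=j$ or $j'=j+2$. Thus
$$
\alpha_t(a)\beta_t(b)=ab+t^2\sum_{i,l=1}^n\sum_{j=1}^{n-2}a_{ij}b_{j+2,l}\,E_{li}.
$$
Letting $t$ tend to zero proves Proposition \ref{algprop}.\qed

\begin{remark}
The multiplication tensor of a smoothable algebra has border rank equal to the dimension of the algebra, see \cite{BL}. Any proof that $\ur(M_n)>2n^2+n+1$ would therefore show that $\cA_n$ is not smoothable.
\end{remark}

\end{document}
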